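# Sign clusters of the Gaussian free field percolate on every transient graph of bounded degree

Claude

*Autonomous unpublished manuscript*

**Abstract.** Consider a transient weighted graph whose vertex weights are at most $\Lambda$. We prove that the critical height for level-set percolation of the Gaussian free field satisfies $h_*\ge 0.478/\sqrt\Lambda$, and that the critical intensity for the vacant set of random interlacements satisfies $u_*\ge 0.114/\Lambda$. No assumption on growth, isoperimetry or symmetry is needed. We also prove that random walk needs time at least of order $|G|^2$ to disconnect $G\times\mathbb Z$, for every finite connected $G$ of bounded degree. With Sznitman's upper bound, this proves a conjecture of Benjamini. The main tool is the divide-and-color representation of the signs of the field.

## 1. Introduction

A *network* is a connected, locally finite graph without loops, with conductances $c_{xy}=c_{yx}>0$ on its edges and $c_{xy}=0$ otherwise. Put $\lambda_x=\sum_y c_{xy}$. The random walk $(X_k)$ jumps from $x$ to $y$ with probability $c_{xy}/\lambda_x$. On a transient network, set
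$$g(x,y)=\frac1{\lambda_y}\sum_{k\ge0}P_x(X_k=y),\qquad \operatorname{cap}(S)=\sum_{x\in S}\lambda_xP_x(X_k\notin S\text{ for all }k\ge1).$$

The Gaussian free field $\varphi$ is the centered Gaussian field with covariance $g$. The vacant set $\mathcal V^u$ of random interlacements is the random set with $\mathbb P(S\subset\mathcal V^u)=e^{-u\operatorname{cap}(S)}$ for all finite $S$. Let $h_*$ be the supremum of the $h$ for which $\{\varphi>h\}$ has an infinite cluster with positive probability. Define $u_*$ in the same way for $\mathcal V^u$.

### Previous results

**Level sets.** The argument of Bricmont, Lebowitz and Maes [BLM] gives $h_*\ge0$ on every transient network [AS]. The strict inequality $h_*>0$, which implies that infinite clusters of both signs exist, has been proved in the following cases.

- It holds on $\mathbb Z^d$ for all $d\ge3$, by Drewitz, Prévost and Rodriguez [DPR1].
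- The same authors [DPR2] extended it to graphs with regular polynomial volume growth and Green function decay, under ellipticity and sectional isoperimetry conditions.
- It holds on several classes of trees [S5, AS], including supercritical Galton–Watson trees [DGP].

On the supercritical Bernoulli cluster of $\mathbb Z^d$, recent work of Chiarini, Liu and Nitzschner [CLN] gives $0\le h_*<\infty$.

**Vacant sets.** The inequality $u_*>0$ is known on $\mathbb Z^d$ [S3, SiS], on certain trees and products $G\times\mathbb Z$ [T, S4], on the graphs of [DPR2], and on supercritical Bernoulli clusters [CLN]. To my knowledge, neither $h_*>0$ nor $u_*>0$ was known for all transient Cayley graphs.

**Cylinders.** For a finite connected graph $G$, let $\mathcal T_G$ be the first time that the range of simple random walk on $G\times\mathbb Z$ separates the two ends. Dembo and Sznitman [DS] showed that $\mathcal T_G=|G|^{2+o(1)}$ for tori. Benjamini conjectured that this holds for all bases of bounded degree (see [S1]). Sznitman [S1, Theorem 1.2 and (1.16)] proved the upper bound: for all $D$ and $\delta>0$,
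$$\lim_{|G|\to\infty,\ \deg G\le D}\ \sup_o P_o\big(\mathcal T_G>|G|^2(\log|G|)^{4+\delta}\big)=0. \tag{1}$$
He obtained the lower bound $|G|^{2-o(1)}$ under additional heat kernel or spectral assumptions. For tori, the exact order and sharp asymptotics are known [S2, LLW].

### New results

Throughout, $\Lambda$ is an upper bound for the weights $\lambda_x$, and
$$\beta=\sqrt{\pi/2},\qquad \gamma=\frac{\int_0^\infty t\,e^{-t^2/2-\beta t}\,dt}{\int_0^\infty e^{-t^2/2-\beta t}\,dt}=0.478\ldots,\qquad m=\frac{\gamma}{\sqrt\Lambda}.$$

**Theorem 1.** *Consider a transient network with $\sup_x\lambda_x\le\Lambda<\infty$. For every finite set $S$ and every $0\le h\le m$,*
$$\mathbb P\big(\text{no infinite cluster of }\{\varphi>h\}\text{ meets }S\big)\le \exp\Big(-\tfrac12(m-h)^2\operatorname{cap}(S)\Big). \tag{2}$$
*The same bound holds with $\mathcal V^{h^2/2}$ in place of $\{\varphi>h\}$. For $0\le h<m$, each of these sets almost surely has an infinite cluster. In particular,*
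$$h_*\ge\frac{\gamma}{\sqrt\Lambda}>0,\qquad u_*\ge\frac{\gamma^2}{2\Lambda}>0.$$

This covers every transient graph of bounded degree, hence every transient Cayley graph and every transient connected subgraph of $\mathbb Z^d$. No lower bound on the conductances is required. The upper bound cannot simply be dropped: there is a tree of unbounded degree with $h_*=u_*=0$ [AS]. We do not address the finiteness of $h_*$ and $u_*$, or the local uniqueness that [DPR2] establishes on its class of graphs.

**Theorem 2.** *Let $G$ be a connected graph with $n\ge2$ vertices and degrees at most $D$. For every starting point $o$ and every $\varepsilon>0$,*
$$P_o(\mathcal T_G\le\varepsilon n^2)\le4\exp\Big(-\frac{\varepsilon^{-1/3}}{640(D+2)}\Big).$$

Together with (1), this shows that $\log\mathcal T_G/\log|G|\to2$ in probability, uniformly over bases of degree at most $D$. This is Benjamini's conjecture.

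### The method

Forsström and Steif [FS] study when a thresholded Gaussian vector is a *divide-and-color* process, meaning that it arises by coloring the blocks of a random partition independently. Building on Lupu [L] and Lupu and Werner [LW], they show that this holds at threshold zero whenever the precision matrix has nonpositive off-diagonal entries. They also express the probability that two points share a block through Sheppard's arcsine formula.

We use these two facts to show that conditioning on a connection, however unlikely it is, raises a local average of the field to at most $\beta$ standard deviations (Lemma 4). It follows that on the outer boundary of a level-set cluster, the field lies on average at least $m$ below the level (Proposition 5). A differential inequality turns this gap into (2).

Boundary gaps of this kind are known for planar lattices [SS, DWW], and [DEPTV] adapts the method of [DWW] to positive levels in the plane. Differentiating in the level to produce the cluster capacity follows the cable-system computations of [DPR3]. Exploring first from a set that must be avoided is in the spirit of [BHK]. The new ingredient is a gap that is uniform over all networks.

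## 2. Divide and color

In Sections 2–4 the network is finite, with vertex set $V$. Fix a nonempty boundary $B\subset V$ and boundary values $f:B\to(-\infty,0]$, and put $U=V\setminus B$. Under $\mathbb P=\mathbb P^f$, the field $\psi$ equals $f$ on $B$ and has density on $\mathbb R^U$ proportional to
$$\exp\Big(-\tfrac12\sum_{\{x,y\}}c_{xy}(\psi_x-\psi_y)^2\Big).$$
Its mean is the harmonic extension of $f$. Its precision matrix is $Q_U$, the restriction to $U$ of $Q(x,y)=\lambda_x1_{x=y}-c_{xy}$.

Call a vertex $x$ *positive* if $\psi_x>0$. For $S\subset V$, let $K(S)$ be the union of the clusters of positive vertices that meet $S$. Write $N(A)$ for the set of vertices with a neighbor in $A$.

Given $\psi$, open each edge $\{x,y\}$ independently with probability $1-\exp(-2c_{xy}(\psi_x\psi_y)^+)$. Call the resulting configuration $\omega$, and call its connected components *blocks*. The sign of $\psi$ is constant on each block. A block is *free* if it does not meet $B$.

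The joint density of $(\psi,\omega)$ is proportional to a product over edges. An edge with conductance $c$ and endpoint values $s,t$ contributes
$$\begin{cases}e^{-c(|s|+|t|)^2/2}&\text{if it is closed},\\[2pt] 1_{st>0}\big(e^{-c(|s|-|t|)^2/2}-e^{-c(|s|+|t|)^2/2}\big)&\text{if it is open}.\end{cases} \tag{3}$$
Flipping the sign of a free block changes none of these factors. This gives the divide-and-color property:

> **(DC)** Given $(|\psi|,\omega)$, the signs of the free blocks are independent and uniform.

For the rest of this section, fix $p:V\to[0,\infty)$ and write
$$Y=\{y:p_y>0\},\qquad \xi=\sum_yp_y\psi_y,\qquad \sigma^2=\operatorname{Var}\xi,\qquad w(C)=\sum_{y\in C}p_y|\psi_y|.$$
For $A\subset V$, let $\mathcal F_A$ be generated by $\psi$ on $A$ and by $\omega$ on the edges with an endpoint in $A$.

**Lemma 3.** *Let $B\subset A\subset V$ and $v\notin A$, and let $C$ be the block of $v$. On the event that all edges between $A$ and $A^c$ are closed,*
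$$\mathbb E\big[w(C)1_{\psi_v>0}\mid\mathcal F_A\big]\le\beta\sigma\,\mathbb P\big(\psi_v>0,\ C\cap Y\ne\emptyset\mid\mathcal F_A\big).$$

*Proof.* By (3), on this event the conditional density of $\psi$ on $A^c$ is proportional to
$$\exp\Big(-\tfrac12\psi^{\mathsf T}Q_{A^c}\psi-\sum_{y\notin A}b_y|\psi_y|\Big),\qquad b_y=\sum_{z\in A}c_{yz}|\psi_z|.$$
Given $\psi$, the edges inside $A^c$ are opened by the original rule.

If $\Theta$ is the hitting time of $1$ by standard Brownian motion, then $e^{-b|t|}=E[e^{-b^2\Theta t^2/2}]$. Apply this at every $y\notin A$. It shows that the conditional law is a mixture of *centered* Gaussian laws with precision matrices $Q_{A^c}+M$, where $M$ is diagonal and nonnegative. It suffices to prove the inequality for one such law $P'$, with $\omega$ sampled as before.

The additional factors are even in each coordinate, so under $P'$ property (DC) holds for all blocks in $A^c$. Put $\xi'=\sum_{y\notin A}p_y\psi_y$. We may assume $Y\not\subset A$, since otherwise both sides vanish. As $(Q_{A^c}+M)^{-1}\le Q_{A^c}^{-1}$ in the sense of quadratic forms,
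$$\sigma'^2:=\operatorname{Var}'(\xi')\le\operatorname{Var}(\xi\mid\psi_A)\le\sigma^2.$$

Let $\chi=\operatorname{sgn}\psi_v$, and let $\rho$ be the correlation of $\psi_v$ and $\xi'$ under $P'$. By (DC) and Gaussian regression,
$$E'[w(C)]=E'[\chi\xi']=\sqrt{2/\pi}\,\rho\,\sigma'.$$
In particular $\rho\ge0$. If $C\cap Y=\emptyset$, flipping $C$ changes $\chi$ and leaves $\xi'$ unchanged. So (DC) and Sheppard's formula give
$$P'(C\cap Y\ne\emptyset)\ge E'[\chi\operatorname{sgn}\xi']=\frac2\pi\arcsin\rho\ge\frac2\pi\rho.$$
Hence $E'[w(C)]\le\beta\sigma P'(C\cap Y\ne\emptyset)$. Since $\chi$ is uniform and independent of $(|\psi|,\omega)$, restricting to $\{\psi_v>0\}$ halves both sides. ∎

**Lemma 4.** *Let $S,W\subset V$ and $\mathcal A=\{K(S)\cap W=\emptyset\}$. Then $\mathbb E[\xi;\mathcal A]\le0$, and*
$$\mathbb E\big[\xi;\ \mathcal A,\ K(S)\cap Y\ne\emptyset\big]\le\beta\sigma\,\mathbb P\big(\mathcal A,\ K(S)\cap Y\ne\emptyset\big).$$

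*Proof.* Fix an ordering of $V$. The *exploration from $S$* reveals blocks $C_1,C_2,\dots$ and their signs as follows. At step $j$, let $v_j$ be the first unrevealed vertex that lies in $S$ or has a revealed positive neighbor, and reveal its block $C_j$. Stop when no such vertex exists. The positive vertices revealed in this way are exactly those of $K(S)$.

Let $\tau$ be the first $j$ such that $C_j$ is positive and meets $Y$, with $\tau=\infty$ if there is none. Then $\{\tau<\infty\}=\{K(S)\cap Y\ne\emptyset\}$.

*Step 1: reduction to one block.* Condition on $(|\psi|,\omega)$ and write $\xi=\sum_C\operatorname{sgn}(C)w(C)$, summing over blocks. Blocks meeting $B$ contribute nonpositive terms. The event $\mathcal A$ is decreasing in the signs of the free blocks. By (DC), $\mathbb E[\xi;\mathcal A]\le0$.

For a free block $C$, the event $\{\tau<\infty,\ C\notin\{C_1,\dots,C_\tau\}\}$ does not depend on the sign of $C$. Its intersection with $\mathcal A$ is therefore decreasing in that sign, so $\operatorname{sgn}(C)$ has nonpositive integral over the intersection. Also, each $C_j$ with $j<\tau$ is either nonpositive or has $w(C_j)=0$. Therefore
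$$\mathbb E[\xi;\mathcal A,\tau<\infty]\le\mathbb E[w(C_\tau);\mathcal A,\tau<\infty]. \tag{4}$$

*Step 2: the last block.* Run a separate exploration from $B\cup W$ to completion, and let $A_0\supset B$ be the set it reveals. The positive vertices of $A_0$ form $K(W)$. This exploration determines $\mathcal A$, because
$$\mathcal A=\{K(W)\cap S=\emptyset\}=\{K(W)\cap K(S)=\emptyset\}.$$

For $j\ge1$, $A\subset V$ and $v\in V$, let $E_{j,A,v}$ be the event that $\mathcal A$ holds, the exploration from $S$ makes a $j$th step, and
$$\tau\ge j,\qquad v_j=v,\qquad A_0\cup C_1\cup\dots\cup C_{j-1}=A.$$
On this event all edges between $A$ and $A^c$ are closed. The event belongs to $\mathcal F_A$, since verifying it only requires revealing blocks contained in $A$.

Suppose that $E_{j,A,v}$ occurs with $v\in A$. Then $v\in A_0$. If $v$ were positive, it would lie in both $K(W)$ and $K(S)$, contradicting $\mathcal A$. So $\tau\ne j$ in this case.

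If $v\notin A$, Lemma 3 and the fact that $w(C)=0$ when $C\cap Y=\emptyset$ give
$$\mathbb E[w(C_j);E_{j,A,v},\tau=j]\le\beta\sigma\,\mathbb P(E_{j,A,v},\tau=j).$$
Sum over $j,A,v$ and use (4). ∎

## 3. A universal height gap

Fix $S\subset U$ and write
$$K=K(S),\qquad \overline K=(S\cup K\cup N(K))\cap U,\qquad \partial K=\overline K\setminus K.$$
Thus $\psi\le0$ on $\partial K$.

**Proposition 5.** *For all $f\le0$, $x\in U$ and $W\subset V$,*
$$\mathbb E^f\big[-\psi_x;\ x\in\partial K,\ K\cap W=\emptyset\big]\ge\frac{\gamma}{\sqrt{\lambda_x}}\ \mathbb P^f\big(x\in\partial K,\ K\cap W=\emptyset\big).$$

*Proof.* Let $K'$ be the set $K(S)$ computed after declaring $x$ nonpositive. It depends only on the field away from $x$. The event in the statement equals $\{\psi_x\le0\}\cap E$, where
$$E=\begin{cases}\{K'\cap W=\emptyset\}&\text{if }x\in S,\\ \{K'\cap W=\emptyset,\ K'\cap N(x)\ne\emptyset\}&\text{if }x\notin S.\end{cases}$$
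We may assume $\mathbb P(E)>0$. Define $q$ by $\mathbb P(-\psi_x\in dt,\,E)=q(t)\,dt$. It is smooth and positive. Put $\xi=\sum_yc_{xy}\psi_y$. Differentiating the Gaussian density in the coordinate $x$ gives
$$\frac{q'(t)}{q(t)}=-\lambda_xt-\mathbb E[\xi\mid E,\ \psi_x=-t]. \tag{5}$$

For $t\ge0$, the law of $\psi$ given $\psi_x=-t$ is a free field with boundary $B\cup\{x\}$ and nonpositive boundary values. Under this law, $\xi$ has variance at most $\lambda_x$. Indeed, $\lambda_x\psi_x-\xi$ differs from $(Q_U\psi_U)_x$ by a constant, so its unconditional variance is $Q(x,x)=\lambda_x$. Conditioning on $\psi_x$ cannot increase this variance.

Apply Lemma 4 to the conditional law, with $p_y=c_{xy}$ and $Y=N(x)$. In both cases it gives
$$\mathbb E[\xi\mid E,\ \psi_x=-t]\le\beta\sqrt{\lambda_x}.$$
By (5), the ratio of $q(t)$ to $q_0(t)=\exp(-\lambda_xt^2/2-\beta\sqrt{\lambda_x}\,t)$ is nondecreasing on $[0,\infty)$. Hence
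$$\frac{\int_0^\infty tq(t)\,dt}{\int_0^\infty q(t)\,dt}\ge\frac{\int_0^\infty tq_0(t)\,dt}{\int_0^\infty q_0(t)\,dt}=\frac\gamma{\sqrt{\lambda_x}}.\qquad∎$$

## 4. A connection estimate on finite networks

An *excursion* is a path $(x_0,\dots,x_\zeta)$, $\zeta\ge2$, whose endpoints lie in $B$ and whose other vertices lie in $U$. Its *trace* is $\{x_1,\dots,x_{\zeta-1}\}$. Give it the mass
$$\nu(x_0,\dots,x_\zeta)=\prod_{i=1}^{\zeta}c_{x_{i-1}x_i}\prod_{i=1}^{\zeta-1}\lambda_{x_i}^{-1}.$$
In words, the first edge is weighted by its conductance, and the path then follows the random walk until it hits $B$. The measure $\nu$ is finite and invariant under reversal.

For $Z\subset B$, let $\nu_Z$ be the restriction of $\nu$ to excursions starting in $Z$. For $A\subset U$, set
$$e_A(x)=\nu_Z(\text{the excursion visits $A$, and first does so at }x),\qquad \operatorname{cap}_Z(A)=\sum_{x\in A}e_A(x).$$

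**Theorem 6.** *Suppose $\lambda_x\le\Lambda$ on $U$. Let $0\le h\le m$ and $f=-h-r$, where $r:B\to[0,\infty)$. Let $Z\subset B$ and $S\subset U$, and put $J=\int r(x_\zeta)\,d\nu_Z$. Then*
$$\mathbb P^f\big(K(S)\cap N(Z)=\emptyset\big)\le\exp\Big((m-h)J-\tfrac12(m-h)^2\operatorname{cap}_Z(S)\Big).$$

*Proof.* For $s\ge0$, let $\mathbb P_s$ be the law with boundary values $f-s1_Z$, and let $\mu_s$ be its mean. Put $\mathcal D=\{K\cap N(Z)=\emptyset\}$ and, for $u\ge0$,
$$F(s,u)=\mathbb E_s\big[e^{-u\operatorname{cap}_Z(\overline K)};\mathcal D\big].$$
This is a finite sum over the possible values of $K$, and it is smooth in $(s,u)$.

*Step 1: the derivative in $s$.* The $s$-derivative of the logarithm of the density of $\mathbb P_s$ is
$$-\sum_{b\in Z,\,y\in U}c_{by}\big(\psi_y-\mu_s(y)\big).$$
Given $\psi_A$, the conditional mean of $\psi-\mu_s$ is harmonic off $A\cup B$ and vanishes on $B$. So the conditional expectation of the last display is $-\sum_{x\in A}e_A(x)(\psi_x-\mu_s(x))$. Each event $\{K=K_0\}$ is determined by the field on the corresponding set $\overline{K_0}$. Consequently,
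$$\partial_sF=\mathbb E_s\Big[e^{-u\operatorname{cap}_Z(\overline K)}\sum_xe_{\overline K}(x)\big(-\psi_x+\mu_s(x)\big);\ \mathcal D\Big]. \tag{6}$$

*Step 2: the mean term.* Let $\hat r$ be the harmonic extension of $r$. Then $\mu_s\ge-h-s-\hat r$. The Markov property of the walk gives $\sum_xe_A(x)\hat r(x)\le J$ for every $A\subset U$. Thus
$$\sum_xe_{\overline K}(x)\mu_s(x)\ge-(h+s)\operatorname{cap}_Z(\overline K)-J. \tag{7}$$

*Step 3: the field term.* On $\mathcal D$, the measure $e_{\overline K}$ is supported on $\partial K$. Indeed, the vertex preceding a visit to $K$ cannot lie in $Z$, so it already lies in $\overline K$.

Fix $x\in U$ and $u\ge0$. There is a finite nonnegative measure $\pi$ on subsets of $U$ such that
$$e_A(x)e^{-u\operatorname{cap}_Z(A)}=\sum_{\Gamma\subset U}\pi(\Gamma)1_{A\cap\Gamma=\emptyset}\qquad\text{whenever }x\in A\subset U.$$
To construct it, take an excursion under $\nu_Z$ that visits $x$, and keep the part of its trace strictly before the first visit to $x$. Let $\Gamma$ be the union of this set with the traces of an independent Poisson process of intensity $u\nu_Z$.

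The event $\mathcal D\cap\{\overline K\cap\Gamma=\emptyset\}$ is empty if $\Gamma$ meets $S$. Otherwise it equals $\{K\cap W=\emptyset\}$ with $W=\Gamma\cup N(\Gamma)\cup N(Z)$. Apply Proposition 5 for each $\Gamma$, sum against $\pi$, and then sum over $x$. This yields
$$\mathbb E_s\Big[e^{-u\operatorname{cap}_Z(\overline K)}\sum_xe_{\overline K}(x)(-\psi_x);\mathcal D\Big]\ge m\,\mathbb E_s\big[\operatorname{cap}_Z(\overline K)e^{-u\operatorname{cap}_Z(\overline K)};\mathcal D\big]=-m\,\partial_uF. \tag{8}$$

*Step 4: integration.* Put $\delta=m-h$. By (6)–(8),
$$\partial_sF+(\delta-s)\,\partial_uF\ge-JF.$$
So $s\mapsto e^{Js}F(s,\delta s-s^2/2)$ is nondecreasing on $[0,\delta]$. Since $S\subset\overline K$,
$$\mathbb P^f(\mathcal D)=F(0,0)\le e^{J\delta}F(\delta,\delta^2/2)\le e^{J\delta-\delta^2\operatorname{cap}_Z(S)/2}.\qquad∎$$

To pass from the field to random walks we use one published result. It is Lupu's signed isomorphism [L], in the form for nonconstant boundary values given by Aru, Lupu and Sepúlveda [ALS, Section 2].

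**Coupling theorem.** *Suppose $f<0$ on $B$. Let $\Xi$ be a Poisson process of excursions with intensity $\frac12f(x_0)f(x_\zeta)\,\nu$. Then $\Xi$ can be coupled with $\psi\sim\mathbb P^f$ so that $\psi<0$ on the trace of every excursion of $\Xi$.*

In that coupling, half the square of the metric-graph field is the occupation field of the excursions and an independent loop soup. The field has constant sign along each excursion, and so it has the sign of the boundary there.

## 5. Proof of Theorem 1

Let $U_n$ be the ball of radius $n$ around a fixed vertex, with $n$ large enough that $S\subset U_n$. Put $B_n=N(U_n)\setminus U_n$. Apply Theorem 6 to the network induced on $U_n\cup B_n$, with $Z=B=B_n$ and $r=0$.

Here $\psi=\varphi^{(n)}-h$, where $\varphi^{(n)}$ is the field with zero boundary values. The killed Green functions increase to $g$, so $\varphi^{(n)}\to\varphi$ in finite-dimensional distributions. By reversal, $\operatorname{cap}_{B_n}(A)$ decreases to $\operatorname{cap}(A)$ for every finite $A$.

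Say that a set of vertices has property $\mathcal D_k$ if it contains no path from $S$ to a vertex at distance $k$ from $S$. This depends on finitely many vertices. For fixed $k$ and large $n$, if $\{\varphi^{(n)}>h\}$ has property $\mathcal D_k$, then $K(S)\cap N(B_n)=\emptyset$. Letting $n\to\infty$ in Theorem 6 gives
$$\mathbb P\big(\{\varphi>h\}\text{ has property }\mathcal D_k\big)\le e^{-(m-h)^2\operatorname{cap}(S)/2}.$$
Letting $k\to\infty$ proves (2).

For the vacant set, the case $h=0$ is trivial. For $h>0$, let $\mathcal V_n$ be the complement in $U_n$ of the traces of a Poisson process of intensity $(h^2/2)\nu$. By the coupling theorem, $\mathcal V_n$ stochastically dominates $\{\varphi^{(n)}>h\}$. Moreover,
$$\mathbb P(A\subset\mathcal V_n)=e^{-h^2\operatorname{cap}_{B_n}(A)/2}\longrightarrow\mathbb P(A\subset\mathcal V^{h^2/2}).$$
By inclusion–exclusion, $\mathcal V_n\to\mathcal V^{h^2/2}$ in finite-dimensional distributions. Taking the same two limits proves the bound for the vacant set.

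Finally, transience provides a unit flow of finite energy from the fixed vertex to infinity. By Thomson's principle, $1/\operatorname{cap}(U_n)$ is at most the energy of this flow on the edges not contained in $U_n$. Hence $\operatorname{cap}(U_n)\to\infty$. Taking $S=U_n$ in the two bounds shows that infinite clusters exist almost surely when $h<m$. ∎

## 6. Proof of Theorem 2

Give $G\times\mathbb Z$ unit conductances and put $\Lambda=D+2$. We may assume that $o$ has height $0$. Let $\tau_L$ be the first time the walk reaches height $\pm L$. We claim that for every integer $L\ge2$,
$$P_o(\mathcal T_G<\tau_L)\le2\exp\Big(-\frac{n}{320\Lambda L}\Big). \tag{9}$$
Put $\kappa=n/(4L)$. If $\kappa<2\Lambda$, the right side exceeds $1$, so assume $\kappa\ge2\Lambda$.

**The field.** Work on $V=G\times\{-L,\dots,L\}$, with
$$B_0=G\times\{-L,L\},\qquad B=B_0\cup\{o\},\qquad Z=G\times\{L\},\qquad S=G\times\{-L+1\}.$$
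Define $R$ by $1/R=\nu_{\{o\}}(x_\zeta\in B_0)$, so that $1/R\le\Lambda$. By reversal and reflection symmetry,
$$\nu_Z(x_\zeta=o)=\frac1{2R}.$$
A walk started at height $L-1$ reaches $S$ before $Z$ with probability $1/(2L-1)$. Discarding the walks that hit $o$ first gives
$$\operatorname{cap}_Z(S)\ge\frac n{2L-1}-\frac1{2R}\ge\kappa.$$

Set $h=m/2$ and $\eta=h\kappa R/2$. Since $\kappa R\ge2$, we have $\eta\ge h$. Take $f=-h$ on $B_0$ and $f(o)=-\eta$. In Theorem 6 we then have $J=(\eta-h)/(2R)\le h\kappa/4$, and so
$$\mathbb P^f\big(K(S)\cap N(Z)=\emptyset\big)\le e^{h^2\kappa/4-h^2\kappa/2}=e^{-h^2\kappa/4}.$$
Let $\Xi$ be the Poisson process in the coupling theorem. With probability at least $1-e^{-h^2\kappa/4}$, some path in $U$ joins height $-L+1$ to height $L-1$ and avoids all traces of $\Xi$.

**The walk.** Take a Poisson process of pairs (time, excursion) with intensity $dt\otimes\nu_{\{o\}}$, $t\ge0$. In time order, its excursions are independent copies of the walk from $o$ run until its next visit to $B$. Let $\ell$ be the time of the first one that ends in $B_0$. Then $\ell$ is exponential with mean $R$. Concatenating the excursions up to and including time $\ell$ produces the walk from $o$ stopped at $\tau_L$.

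The excursions with time at most $h\eta/2$ have intensity $(h\eta/2)\nu_{\{o\}}$. This is at most the intensity of $\Xi$, because $|f(o)|=\eta$ and $|f|\ge h$. We may therefore realize them as part of $\Xi$. Outside an event of probability
$$P(\ell>h\eta/2)=e^{-h\eta/(2R)}=e^{-h^2\kappa/4},$$
every vertex visited before $\tau_L$ is then either $o$ or in a trace of $\Xi$.

If both good events occur, the path found above avoids the walk before $\tau_L$. Extending it vertically joins the two ends of the cylinder. Hence
$$P_o(\mathcal T_G<\tau_L)\le2e^{-h^2\kappa/4}=2\exp\Big(-\frac{\gamma^2n}{64\Lambda L}\Big).$$
Since $\gamma^2>1/5$, this proves (9).

**Choice of $L$.** If $\varepsilon^{1/3}n\le1$, then $\varepsilon n^2<1$. The probability in Theorem 2 is then zero, because the walk must visit all $n\ge2$ vertical lines before it disconnects the cylinder.

Otherwise take $L=\lceil\varepsilon^{1/3}n\rceil$, so that $2\le L\le2\varepsilon^{1/3}n$. The height of the walk is a martingale with increments bounded by $1$. The maximal Azuma–Hoeffding inequality and (9) give
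$$P_o(\mathcal T_G\le\varepsilon n^2)\le P_o(\tau_L\le\varepsilon n^2)+P_o(\mathcal T_G<\tau_L)\le2e^{-\varepsilon^{-1/3}/2}+2e^{-\varepsilon^{-1/3}/(640\Lambda)}.$$
This proves Theorem 2. ∎
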